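# Existence of the dynamical exponent for the critical 2D Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dynamic scaling hypothesis predicts that a single exponent $z$ governs the Glauber dynamics of the critical planar Ising model. Lubetzky and Sly confined the mixing time on $(\mathbb Z/n\mathbb Z)^2$ between two powers of $n$, but the existence of the exponent remained open. We prove that it exists: the inverse spectral gap and the mixing time are both $n^{z+o(1)}$. On $\mathbb Z^2$, the magnetization from the all-plus state decays as $t^{-1/(8z)+o(1)}$, and the equilibrium autocorrelation as $t^{-1/(4z)+o(1)}$. The main step shows that a slowdown along one sequence of scales can be encoded in the magnetization field, and therefore recurs at all scales.

## 1. Introduction

The Ising model on a finite graph $G=(V,E)$ at inverse temperature $\beta$ is the probability measure on $\{\pm1\}^V$ given by
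$$\mu_G(\sigma)\propto\exp\Big(\beta\sum_{xy\in E}\sigma_x\sigma_y\Big).$$
It corresponds to the case $q=2$ of the random cluster (FK) model. On $\mathbb Z^2$ it has a continuous transition at $\beta_c=\frac12\log(1+\sqrt2)$. The equilibrium at $\beta_c$ is well understood: crossing probabilities are non-degenerate [DHN], and the spin correlations and the magnetization field have scaling limits [CHI, CGN].

The heat-bath Glauber dynamics $(X_t)_{t\ge0}$ resamples each spin at rate one from its conditional law given the others. According to the dynamic scaling hypothesis [HH], at $\beta_c$ it equilibrates a region of diameter $n$ in time $n^z$, where $z$ is the *dynamical critical exponent*. Simulations give $z\approx2.167$ [NB]. Unlike the static exponents, $z$ has no accepted exact prediction. Gheissari and Lubetzky [GL20] state the same conjecture for all continuous transitions of the planar FK model.

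Rigorous work has produced bounds. Lubetzky and Sly [LS] proved that the inverse gap of the Ising dynamics lies between $cn^{7/4}$ and $n^C$. Masaoka, Soejima and Watanabe [MSW] raised the lower exponent to $2$. Gheissari and Lubetzky obtained a polynomial upper bound for the 3-state Potts model [GL18], and a quasi-polynomial one for the FK dynamics with $1<q\le4$ [GL20]. Hu [Hu] deduced polynomial relaxation in infinite volume from finite-volume hypotheses. The recursions behind these upper bounds lose an uncontrolled factor at every scale, so they cannot show that $\log t_{\rm mix}/\log n$ converges. We prove this convergence for the Ising model.

**Theorem 1.** *There exists $z\in(0,\infty)$ such that the Glauber dynamics for the critical Ising model on $(\mathbb Z/n\mathbb Z)^2$ satisfies*
$$\lim_{n\to\infty}\frac{\log \mathrm{gap}^{-1}}{\log n}=\lim_{n\to\infty}\frac{\log t_{\rm mix}}{\log n}=z .$$

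The same exponent governs the dynamics in infinite volume, through the predicted scaling relations. Let $\mu$ denote the critical Gibbs measure on $\mathbb Z^2$.

**Theorem 2.** *For the critical Glauber dynamics on $\mathbb Z^2$, started from all-plus and from $\mu$ respectively,*
$$\mathbb E_+[X_t(0)]=t^{-1/(8z)+o(1)},\qquad \mathbb E_\mu[X_0(0)X_t(0)]=t^{-1/(4z)+o(1)}\qquad(t\to\infty).$$

**Remark 1.1.** The lower bound $\mathrm{gap}^{-1}\ge n^{z-o(1)}$ also holds on an $n\times n$ box, uniformly over boundary conditions. We prove the matching upper bound only on the torus.

**Remark 1.2.** By comparison of Dirichlet forms, the gap has the same exponent for every reversible single-site dynamics with rates bounded above and below, such as Metropolis.

**Remark 1.3.** The proof does not give the value of $z$. It uses the monotonicity of the Ising spins, and it does not settle the corresponding question for the Potts or FK dynamics.

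### 1.1. Main techniques

The argument pairs a submultiplicative inequality with a supermultiplicative one, as in the construction of the resistance exponent of the Sierpiński carpet [BB, KZ]. Here there is no exact self-similarity, and the scaling limit of the equilibrium measure has to replace it.

**1.1.1. The exponent.** Let $\mathcal E_\ell$ be the Dirichlet form of the dynamics that resamples $\ell\times\ell$ blocks. The best constant in $\mathcal E_{R\ell}\le\Theta\,\mathcal E_\ell$ is submultiplicative. We define $z$ as its growth exponent in $R$, after taking $\limsup_{\ell\to\infty}$. The upper bounds follow quickly. For the lower bounds, the definition supplies only near-extremal functions along a possibly sparse sequence of scales. These functions may depend on the whole torus, and on its microscopic details.

**1.1.2. Finding a slow magnetization.** A near-extremal function evolves slowly in some box whose exterior is frozen. To release the exterior, we surround the center of the box by a smooth magnetic field that screens the boundary influence. The field comes from a noisy observation of the spins (§3.3). Monotonicity then yields a slow increasing function that is local (§4.2). Averaging its translates gives a slow approximation of the magnetization itself (§3.4).

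**1.1.3. Transport between scales.** We show that any function with small $\mathcal E_\ell$ is close to a function of block magnetizations whose gradient is comparably small (§4.1). Since block magnetizations have a scaling limit, this carries the slow function to every large scale. Moreover, the block magnetizations may be replaced by approximations of *fixed* accuracy, however many blocks there are. Substituting the slow approximations from the previous scale then multiplies the relaxation times (§5.3).

## 2. Preliminaries

Throughout, $\beta=\beta_c$. The constants $c,C>0$ may change from line to line, and depend only on parameters that have been fixed. A *dyadic* number is a power of $2$, and $\|\cdot\|$ is the $L^2$ norm.

### 2.1. The Ising model

**Notation.** Let $\Lambda_r=[-r/2,r/2)^2\cap\mathbb Z^2$. An *$r$-square* is a translate $b$ of $\Lambda_r$, and $kb$ is the concentric $kr$-square. The *$r$-grid* is the tiling by the squares $rx+[0,r)^2$, $x\in\mathbb Z^2$. Set
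$$M_b=r^{-15/8}\sum_{x\in b}\sigma_x,\qquad M_r=M_{\Lambda_r}.$$
We write $\mu_V^\xi$ for the measure on $V$ with boundary condition $\xi\in\{\pm1\}^{\partial V}$. The symbols $E_V,\operatorname{Var}_V,\operatorname{Cov}_V,\operatorname{Ent}_V$ are conditional on the spins outside $V$. For a measure $\nu$ and a finitely supported field $h$, let $\nu^h\propto e^{\langle h,\sigma\rangle}\nu$. Finally,
$$\Delta_r(v)=\mu^+_{\Lambda_r}(v)-\mu^-_{\Lambda_r}(v),\qquad \operatorname{osc}v=\max v-\min v,\qquad\Gamma_{xy}=\mu(\sigma_x\sigma_y).$$

**Correlation inequalities.** The measures $\mu_V^{\xi,h}$ satisfy the FKG inequality and increase stochastically with $\xi$. Hence $E_V$ preserves increasing functions, and
$$\operatorname{Cov}(f,g)\le\operatorname{Cov}(f,g')\quad\text{whenever $f$ and $g'-g$ are increasing.}\tag{2.1}$$
Let $\varphi$ be a centered Gaussian vector with covariance $\Gamma^+_{xy}=\mu_V^+(\sigma_x\sigma_y)$. The Griffiths comparison inequality, Newman's Gaussian inequality [Ne] and the GHS inequality give
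$$|\mu_V^\xi(\sigma_{x_1}\cdots\sigma_{x_{2k}})|\le\mathbb E[\varphi_{x_1}\cdots\varphi_{x_{2k}}],\qquad \Gamma^+_{xy}\le\Gamma_{xy}+\mu_V^+(\sigma_x)\mu_V^+(\sigma_y).\tag{2.2}$$

**The scaling limit.**

**Theorem 2.1** ([CHI, §1.1], [CGN]).

(a) *$\Gamma_{xy}\sim c_0|x-y|^{-1/4}$ for some $c_0>0$, and $\mu^+_{\Lambda_r}(\sigma_0)\asymp r^{-1/8}$.*

(b) *Let $x_1,\dots,x_4\in\mathbb R^2$ be distinct, $d_{ij}=|x_i-x_j|$ and $\vartheta=(d_{13}d_{24}/d_{14}d_{23})^{1/2}$. As $r\to\infty$,*
$$r^{1/2}\mu\Big(\prod_i\sigma_{\lfloor rx_i\rfloor}\Big)\to \frac{c_0^2}{(d_{12}d_{34})^{1/4}}\Big[\frac{\vartheta+\vartheta^{-1}}2+\frac{d_{12}d_{34}}{2(d_{13}d_{14}d_{23}d_{24})^{1/2}}\Big]^{1/2}.$$

(c) *Fix a dyadic $k\ge2$. Under $\mu^+_{\Lambda_{kr}}$, the vector $(M_b)$, indexed by the squares of the $r$-grid in $\Lambda_{kr}$, converges in law as $r\to\infty$.*

In particular $\mu(M_r^2)\asymp1$. By (a) and (2.2), if $h$ is supported on an $r$-square $b$ and $\|h\|_\infty\le ar^{-15/8}$, then
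$$\mu_b^\xi(\cosh\langle h,\sigma\rangle)\le e^{Ca^2}\quad\text{for every }\xi.\tag{2.3}$$

**Russo–Seymour–Welsh estimates.**

**Theorem 2.2** ([DHN]). *For the critical FK–Ising model on a rectangle of bounded aspect ratio, the probabilities of primal and dual crossings between opposite sides are bounded below, uniformly in the size and the boundary condition.*

**Theorem 2.3** ([KT, Theorem 1]). *For each $\rho\ge1$ there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ with the following property. Consider a positively associated bond percolation that is invariant under the symmetries of $\mathbb Z^2$. If it crosses a $2\rho n\times2n$ rectangle in the short direction with probability $p$, then it crosses in the long direction with probability at least $\psi_\rho(p)$.*

Let $\phi_W$ be the wired critical FK measure on the edges touching a finite set $W$. Open paths are not allowed to use the wiring. The next coupling is the one used in [LS].

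**Lemma 2.4.** *Suppose $\xi,\xi'$ agree off $D\subset\partial W$. One can couple $\sigma\sim\mu_W^\xi$, $\sigma'\sim\mu_W^{\xi'}$ and $\omega\sim\phi_W$ so that $\sigma_x=\sigma'_x$ unless $x$ is joined to $D$ in $\omega$.*

*Proof.* The FK representation of each spin measure is $\phi_W$ conditioned on a decreasing event. Explore the $\omega$-cluster of $D$ edge by edge, using the same uniform variable for all three FK configurations. By FKG, the two conditioned configurations stay below $\omega$. When the exploration ends, all edges from the cluster to the rest of $W$ are closed. The remaining spins therefore have the same conditional law under $\xi$ and $\xi'$. ∎

### 2.2. Markov chain mixing times

For a measure $\nu$ on $\{\pm1\}^V$, the *$\ell$-block dynamics* resamples $b\cap V$ at rate $\ell^{-2}$, for every $\ell$-square $b$. Its Dirichlet form is
$$\mathcal E^\nu_\ell(f)=\ell^{-2}\sum_b\nu\big(\operatorname{Var}_\nu(f\mid\sigma_{V\setminus b})\big).$$
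We omit $\nu$ when it is clear. The case $\ell=1$ is the Glauber dynamics. Its gap is $\inf_f\mathcal E_1(f)/\operatorname{Var}f$, and $t_{\rm mix}$ is the time at which its worst-case total variation distance from $\nu$ reaches $1/4$. Always $t_{\rm mix}\ge c\,\mathrm{gap}^{-1}$; see [LPW, Ma] for background. By the spectral theorem, the semigroup $P_t$ of the $\ell$-block dynamics satisfies
$$\|f-P_tf\|^2\le t\,\mathcal E_\ell(f),\qquad\mathcal E_\ell(P_tf)\le\|f\|^2/t.\tag{2.4}$$

## 3. Equilibrium estimates

### 3.1. Ratio mixing and block inequalities

**Lemma 3.1.** *Let $W,D_1,D_2$ be disjoint finite sets, with $D_1$ not adjacent to $D_2$, and fix all other spins. Suppose $S\subset W$ meets every path from $D_1$ to $D_2$ through $W$. Let $p$ be the $\phi_W$-probability that $S$ is not joined to $D_1\cup D_2$. Then the conditional laws of $\sigma_{D_1}$, given any two values of $\sigma_{D_2}$, have ratio at most $p^{-2}$.*

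*Proof.* Given $\sigma_{D_1}=\eta$ and $\sigma_{D_2}=\zeta$, the law of $\sigma_S$ has the form $P_{\eta\zeta}(s)=a(\eta,s)a'(s,\zeta)/Z_{\eta\zeta}$, where $Z_{\eta\zeta}$ is the partition function of $W$. Therefore
$$\sqrt{Z_{\eta\zeta}Z_{\eta'\zeta'}}\sum_s\sqrt{P_{\eta\zeta}P_{\eta'\zeta'}}=\sqrt{Z_{\eta\zeta'}Z_{\eta'\zeta}}\sum_s\sqrt{P_{\eta\zeta'}P_{\eta'\zeta}} .$$
The left sum is at least $p$ by Lemma 2.4, and the right sum is at most $1$. Thus $Z_{\eta\zeta}/Z_{\eta\zeta'}$ varies with $\eta$ by a factor of at most $p^{-2}$. ∎

Take $W$ to be an annulus, and use Theorem 2.2 to place a dual circuit on each side of its middle line. For fixed $\alpha<1$ and every $\xi$, this gives
$$C^{-1}\mu\le\mu^\xi_{\Lambda_L}\le C\mu\qquad\text{on the spins of }\Lambda_{\alpha L}.\tag{3.1}$$
By conditioning, the same holds for the measure on any domain or torus containing $\Lambda_L$.

**Lemma 3.2.** *Let $V$ be a rectangle with any boundary condition, or a torus, with sides in $[\ell,J\ell]$ and Gibbs measure $\nu$. There is a family $\mathcal B$ of at most $CJ^2$ $\ell$-squares in $V$, independent of the boundary condition, such that for all $f$,*
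$$\operatorname{Var}_\nu f\le e^{CJ^2}\sum_{b\in\mathcal B}\nu(\operatorname{Var}_bf),\qquad \operatorname{Ent}_\nu f^2\le\sum_{b\in\mathcal B}\nu(\operatorname{Ent}_bf^2)+CJ^2\nu(f^2).$$

*Proof.* For bounded $\ell$, the measure $\nu$ is within a factor $e^{CJ^2}$ of uniform, and both claims follow. Otherwise cut $V$ into $4k$ horizontal strips of heights between $\ell/10$ and $\ell/3$. Let $D_1$ and $D_2$ be the unions of the strips numbered $0$ and $2$ modulo $4$, and let $S$ consist of the middle rows of the odd strips. By Theorem 2.2, Lemma 3.1 applies with $p\ge e^{-CJ^2}$. So the law of $(\sigma_{D_1},\sigma_{D_2})$ has density in $[p^2,p^{-2}]$ relative to the product of its marginals.

Let $U_i=V\setminus D_i$. On mean-zero functions $\|E_{U_1}E_{U_2}\|\le1-p^2$, whence $\|E_{U_1}+E_{U_2}\|\le2-p^2$ and
$$\operatorname{Var}_\nu f\le p^{-2}\sum_i\nu(\operatorname{Var}_{U_i}f).$$
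If $\nu(f^2)=1$, Jensen's inequality gives, as in [Ce],
$$\operatorname{Ent}_\nu f^2-\sum_i\nu(\operatorname{Ent}_{U_i}f^2)\le\log\nu(E_{U_1}f^2\cdot E_{U_2}f^2)\le\log p^{-2}.$$
Repeat the argument inside each $U_i$ with vertical strips. This leaves four sets, each a union of non-adjacent rectangles with sides at most $\ell$. Tensorize over these rectangles, and enlarge each to an $\ell$-square in $V$. ∎

Summing over translates shows that on a torus
$$\mathcal E_{2\ell}\le C\,\mathcal E_\ell.\tag{3.2}$$

### 3.2. Disagreement percolation

We use a form of the cluster swapping of Sheffield [Sh] and Aizenman, Harel and Peled [AHP]. Crossing estimates for it at $\beta_c$ were developed by Ding, Huang and Xia [DHX]. We derive the one we need from Theorem 2.3.

Sample $\sigma\sim\nu=\mu_V^{\xi,h}$ and $\sigma'\sim\nu'=\mu_V^{\xi',h}$ independently, and mark each edge independently with probability $1-e^{-4\beta}$. An edge is *active* if it is marked and $\sigma=1$, $\sigma'=-1$ at both endpoints. Denote the law by $\mathbb P_V^{\xi,\xi',h}$, and by $\mathbb P$ when $\nu=\nu'=\mu$. The active edges are increasing in $\sigma$, $-\sigma'$ and the marks. Hence they satisfy FKG, increase with $\xi$, and decrease with $\xi'$.

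Suppose $\xi\ge\xi'$, and let $\mathcal C$ be the union of the active clusters meeting $\partial V$. Given $\sigma+\sigma'$, the field $(\sigma-\sigma')/2$ is a zero-field Ising model at inverse temperature $2\beta$ on $\{\sigma\ne\sigma'\}$, and $\mathcal C$ is the boundary cluster of its Edwards–Sokal representation. The other clusters carry independent fair signs. Thus, given $\mathcal C$, exchanging $\sigma$ and $\sigma'$ off $\mathcal C$ preserves their law. For a function $v$ of $\sigma_S$ it follows that
$$|\nu(v)-\nu'(v)|\le\operatorname{osc}v\cdot\mathbb P_V^{\xi,\xi',h}(\mathcal C\cap S\ne\emptyset),\qquad\nu(\sigma_x)-\nu'(\sigma_x)=2\,\mathbb P_V^{\xi,\xi',h}(x\in\mathcal C),\tag{3.3}$$
$$\mathbb E[v(\sigma)-v(\sigma')\mid\mathcal C]\ge0\quad\text{if $v$ is increasing.}\tag{3.4}$$
Taking $\xi=\xi'$, $h=0$ and $V\uparrow\mathbb Z^2$, the same representation gives $\mathbb P(x\leftrightarrow y)\le\Gamma_{xy}$.

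**Lemma 3.3.** *For an $r$-square $b$, let $\mathcal F_b$ be the event that $3b\setminus2b$ contains an active circuit around $2b$ that is joined within $3b$ to at least $c_1r^{15/8}$ sites of $b$. If $c_1>0$ is small, then $\mathbb P(\mathcal F_b)\ge c$ for all large dyadic $r$.*

*Proof.* Take $b=\Lambda_r$. Apply (3.3) on $\Lambda_{4r}$, with boundary conditions $(+,-)$, to $v=E_{\Lambda_r}\sigma_0$. It shows that $\mathcal C$ meets $\Lambda_{2r}$ with probability at least $\Delta_{4r}(\sigma_0)/\Delta_r(\sigma_0)\ge c$. By (3.1), the annulus $3b\setminus2b$ is crossed with $\mathbb P$-probability at least $c$. Theorem 2.3 and FKG then give a circuit with probability at least $c$.

Similarly, (3.3) and (3.1) show that each $x\in b$ is joined to the complement of $3b$ with probability at least $cr^{-1/8}$. Let $N$ count the sites of $b$ joined to the innermost circuit. By FKG, $\mathbb EN\ge cr^{15/8}$, whereas $\mathbb EN^2\le\sum_{x,y\in b}\Gamma_{xy}\le Cr^{15/4}$. The Paley–Zygmund inequality concludes the proof. ∎

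The next lemma says that an increasing function, seen from outside, is comparable to a single spin.

**Lemma 3.4.** *Let $r$ be large and dyadic, and let $v$ be an increasing function of $\sigma_{\Lambda_{2r}}$. Then both*
$$E_{\Lambda_{4r}}\big(v-cr^{1/8}\Delta_{3r}(v)\,\sigma_0\big)\quad\text{and}\quad E_{\Lambda_{4r}}\big(Cr^{1/8}(\operatorname{osc}v)\,\sigma_0-v\big)$$
*are increasing.*

*Proof.* Let $\xi\ge\xi'$ be boundary conditions on $\Lambda_{4r}$, and let $p$ be the probability that $\mathcal C$ meets $\Lambda_{2r}$. By FKG, (3.1) and Lemma 3.3, with probability at least $cp$ the set $\mathcal C$ contains a circuit of $\Lambda_{3r}\setminus\Lambda_{2r}$. On this event, condition on the outermost circuit and on everything outside it. Inside, $\sigma$ has plus boundary conditions and $\sigma'$ has minus boundary conditions, so the mean of $v(\sigma)-v(\sigma')$ is at least $\Delta_{3r}(v)$. Using (3.4) on the complementary event, and (3.3) for the upper bound,
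$$c\,p\,\Delta_{3r}(v)\le\nu(v)-\nu'(v)\le p\operatorname{osc}v .$$
For $v=E_{\Lambda_r}\sigma_0$ this reads $\nu(\sigma_0)-\nu'(\sigma_0)\asymp p\,r^{-1/8}$. Eliminating $p$ proves the lemma. ∎

### 3.3. Noisy observations

Let $A$ be a finite set and $(\mathsf B_s)$ a standard Brownian motion in $\mathbb R^A$. For $\sigma\sim\nu$ independent of $\mathsf B$, set
$$Y_s=s\sigma_A+\mathsf B_s .$$
This is the stochastic localization process [El, EM]. Given $\sigma$, the law of $Y_s$ has density $\mathcal Z(\sigma)=\exp(\langle\mathsf B_s,\sigma\rangle-s|A|/2)$ relative to that of $\mathsf B_s$. Hence the law of $\sigma$ given $Y_s$ is $\nu^{Y_s}$. Also,
$$\mathbb E_{\mathsf B}\prod_i\mathcal Z(\sigma^i)=\exp\Big(s\sum_{i<j}\langle\sigma^i_A,\sigma^j_A\rangle\Big).\tag{3.5}$$
When $A$ is a union of squares of the $r$-grid, let $\Pi$ be the projection that averages over each of these squares and vanishes off $A$. For $r=1$ it is $\mathbf 1_A$. Put $\Psi=\langle\sigma,\Pi\sigma\rangle-\mu(\langle\sigma,\Pi\sigma\rangle)$.

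**Lemma 3.5.** *Suppose $A$ lies in an $\ell$-square $b$, and let $\sigma\sim\mu_b^\xi$ and $\sigma'\sim\mu_b^{\xi'}$ be independent. For $0\le a\le c\ell^{-7/4}$,*
$$\mathbb E\,e^{a|\langle\sigma,\Pi\sigma'\rangle|}\le C,\qquad\mathbb E\,e^{a\Psi}\le C.$$

*Proof.* Let $H=\Pi\Gamma^+\Pi$, with $\Gamma^+$ defined on $b$. By (2.2) and Theorem 2.1(a),
$$\|H\|_{\rm HS}\le C\ell^{7/4},\qquad\operatorname{tr}H\le\mu(\langle\sigma,\Pi\sigma\rangle)+C\ell^{7/4}.$$
The entries of $\Pi$ are nonnegative. We may therefore expand in power series and replace the spins by Gaussians, using (2.2). This gives
$$\mathbb E\cosh(a\langle\sigma,\Pi\sigma'\rangle)\le\det(1-a^2H^2)^{-1/2}\le C,\qquad \mathbb E\,e^{a\langle\sigma,\Pi\sigma\rangle}\le\det(1-2aH)^{-1/2}\le Ce^{a\operatorname{tr}H}.\qquad∎$$

The field $Y_s$ is too rough to be a bounded perturbation of $\mu$. The next lemma, related to the chaos expansions of [CSZ], allows us to smooth it.

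**Lemma 3.6.** *Fix $S,\delta>0$. Let $m$ be a sufficiently large dyadic number, and let $L$ be dyadic and sufficiently large given $m$. Let $A\subset\Lambda_L$ be a union of squares of the $(L/m)$-grid, let $s\le SL^{-7/4}$, and let $\sigma\sim\mu$. Then for every $u$ with $|u|\le1$,*
$$\mathbb E\,|\mu^{Y_s}(u)-\mu^{\Pi Y_s}(u)|\le\delta .$$

*Proof.* Set
$$\bar{\mathcal Z}=\mathbb E_{\mathsf B}[\mathcal Z\mid\Pi\mathsf B_s]=\exp\big(\langle\Pi\mathsf B_s,\sigma\rangle-\tfrac s2\langle\sigma,\Pi\sigma\rangle\big),\qquad\hat{\mathcal Z}=\bar{\mathcal Z}e^{s\Psi/2}.$$
Then $\hat{\mathcal Z}$ is a constant multiple of $e^{\langle\Pi\mathsf B_s,\sigma\rangle}$. The expectation in the lemma is thus at most
$$2\sup_{|v|\le1}\mathbb E_{\mathsf B}|\mu(v\mathcal Z)-\mu(v\hat{\mathcal Z})|\le2\big(\mathbb E\,|e^{s\langle\sigma_A,\sigma'_A\rangle}-e^{s\langle\sigma,\Pi\sigma'\rangle}|\big)^{1/2}+2\mu(|e^{s\Psi/2}-1|),$$
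where $\sigma,\sigma'\sim\mu$ are independent. Here the first term bounds the $L^2$ norm of $\mu(v\mathcal Z)-\mu(v\bar{\mathcal Z})$, by orthogonality and (3.5).

The three exponentials are bounded in $L^2$, uniformly in large $m$ and $L$. To see this, tile $\Lambda_L$ by squares of side $L/j$, with $j=j(S)$ large and dyadic. Split these into four classes of non-adjacent squares, and use Hölder's inequality, conditional independence and Lemma 3.5. It therefore suffices to show that $L^{-7/4}\langle\sigma,(\mathbf 1_A-\Pi)\sigma'\rangle$ and $L^{-7/4}\Psi$ tend to $0$ in $L^2$, as $L\to\infty$ and then $m\to\infty$.

The $L^2$ norm of the first is $L^{-7/4}\|(\mathbf 1_A-\Pi)\Gamma(\mathbf 1_A-\Pi)\|_{\rm HS}$. This tends to $0$, because the rescaled kernel $L^{1/4}\Gamma$ converges in $L^2$ to $c_0|x-y|^{-1/4}$.

For the second, we have
$$L^{-7/2}\mu(\Psi^2)=m^{-7/2}\sum_{b,b'}\operatorname{Cov}_\mu(M_b^2,M_{b'}^2),$$
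where $b,b'$ range over the grid squares in $A$. Each covariance is bounded, by (2.3). If $x_1,x_2$ lie in one unit square and $x_3,x_4$ in another at distance $d\ge2$, the bracket in Theorem 2.1(b) is $1+O(d^{-2})$. By dominated convergence, justified by (2.2), the corresponding covariance has a limit of size $O(d^{-2})$. The total is $O(m^{-3/2}\log m)$. ∎

We now show that a strong enough observation screens the boundary condition. The counting is in the spirit of Aizenman and Wehr [AW]. For fields independent of the spins, much sharper estimates are proved in [DHX].

**Proposition 3.7.** *Fix $0<\alpha_1<\alpha_2<\alpha_3$ and $\delta>0$. Let $V=\Lambda_{\alpha_3L}$ and $A=\Lambda_{\alpha_2L}\setminus\Lambda_{\alpha_1L}$. For a field $h$ on $A$, let $p(h)$ be the maximum over $\xi,\xi'$ of the total variation distance between $\mu_V^{\xi,h}$ and $\mu_V^{\xi',h}$ on $\Lambda_{\alpha_1L}$. There is $S$ such that, for every large $L$, some $s\in[L^{-7/4},SL^{-7/4}]$ satisfies $\mathbb E\,p(Y_s)\le\delta$ when $\sigma\sim\mu$.*

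*Proof.* Let $\bar p(h)=\mathbb P_V^{+,-,h}(\mathcal C\cap\Lambda_{\alpha_1L}\neq\emptyset)$. By (3.3) and monotonicity, $p\le2\bar p$. By (3.1) we may take $\sigma\sim\mu_V^+$.

Let $\mathbf m^\pm_s$ be the mean of $\sigma_A$ under $\mu_V^{\pm,Y_s}$. It is the drift of $Y$, in its own filtration, when $\sigma\sim\mu_V^\pm$. By (3.1), the two laws of $Y$ have bounded relative entropy. Girsanov's formula therefore gives
$$\int_0^\infty\mathbb E\,|\mathbf m_s^+-\mathbf m_s^-|^2\,ds\le C.\tag{3.6}$$
We bound the integrand from below.

Let $\theta$ be a small constant, and choose a dyadic $\ell$ with $s\ell^{7/4}\in[\theta/4,\theta]$. Consider the squares $b$ of the $\ell$-grid with $4b\subset A$. By Lemma 3.3 and (3.1), $\mathbb P_{4b}^{-,+,0}(\mathcal F_b)\ge2c_2$ for some $c_2>0$. Call $b$ *good* for $h$ if $\mathbb P_{4b}^{-,+,h}(\mathcal F_b)\ge c_2$. For $h=\mathsf B_s$ this probability equals
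$$\mathbb E_{4b}^{-,+,0}[\mathbf 1_{\mathcal F_b}\mathcal Z(\sigma)\mathcal Z(\sigma')]\,\big/\,\mathbb E_{4b}^{-,+,0}[\mathcal Z(\sigma)\mathcal Z(\sigma')],$$
with $\mathcal Z$ formed on $4b$. By (3.5), Lemma 3.5 and Hölder's inequality, the numerator and denominator converge in $L^2$ to their zero-field values as $\theta\to0$, uniformly in $\ell$.

Given $\sigma$ and $\mathsf B$ outside $4b$, the law of $Y_s$ on $4b$ has an $L^2$-bounded density relative to that of $\mathsf B_s$, again by Lemma 3.5. So the conditional probability that $b$ is bad for $Y_s$ is at most some $\epsilon(\theta)$, which tends to $0$ with $\theta$.

Every path across $A$ visits a self-avoiding chain of $N=\lfloor cL/\ell\rfloor$ of these squares. Let $\mathcal G_s$ be the event that at least half of the squares in every such chain are good for $Y_s$. Fix $\theta$ small. A union bound shows that $\mathcal G_s$ fails with probability at most $CN^28^N\epsilon(\theta)^{N/32}\le CN^22^{-N}$.

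If $\mathcal C$ meets $b$ and $\mathcal F_b$ occurs, then $|\mathcal C\cap b|\ge c_1\ell^{15/8}$. On $\mathcal G_s$, FKG and (3.3) therefore give
$$\sum_{x\in A}(\mathbf m_s^+-\mathbf m_s^-)_x\ge c\,\ell^{15/8}\sum_{b\text{ good}}\mathbb P_V^{+,-,Y_s}(\mathcal C\cap b\neq\emptyset)\ge c\,\ell^{15/8}N\,\bar p(Y_s).$$
By Cauchy–Schwarz, $|\mathbf m_s^+-\mathbf m_s^-|^2\ge c\,\ell^{7/4}\bar p(Y_s)^2\ge c\,\bar p(Y_s)^2/s$ on $\mathcal G_s$. By (3.6), for fixed large $S_0<S$ and all large $L$, some $s\in[S_0L^{-7/4},SL^{-7/4}]$ has
$$\mathbb E[\bar p(Y_s)^2;\mathcal G_s]\le C/\log(S/S_0).$$
Choose $S_0$ so that $\mathcal G_s$ is likely throughout this range, and then choose $S$ large. ∎

### 3.4. Averages of increasing functions

The next result is a ratio limit theorem, comparable to Kesten's [Ke]. It says that on large scales an increasing local function acts as a multiple of the spin.

**Proposition 3.8.** *For all $\gamma,\delta>0$ there is a dyadic $K$ such that the following holds for large dyadic $L$. Let $u$ be an increasing function of $\sigma_{\Lambda_L}$ with $|u|\le1$ and $\operatorname{Cov}_\mu(u,M_L)\ge\gamma$. Then some function $\tilde M$ of $\sigma_{\Lambda_{KL}}$ satisfies*
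$$\|\tilde M-M_{KL}\|_\mu\le\delta,\qquad\mathcal E^\mu_\ell(\tilde M)\le\mathcal E^\mu_\ell(u)\quad\text{for all }\ell\le L.$$

*Proof.* Center $u$, so that $|u|\le2$.

*Step 1: $\Delta_{3L}(u)\ge c(\gamma)>0$.* Let $1+\rho$ be the density of $\mu^+_{\Lambda_{3L}}$ relative to $\mu$ on $\Lambda_L$. Then $\rho$ is increasing, bounded and centered, and $\mu(\rho\sigma_x)\ge cL^{-1/8}$ for $x\in\Lambda_L$. Take $A=\Lambda_L$ and $s=\theta L^{-7/4}$. By FKG for $\mu^{Y_s}$,
$$\Delta_{3L}(u)\ge\mu(u\rho)\ge\mathbb E[\mu^{Y_s}(u)\mu^{Y_s}(\rho)]=\mathbb E_{\mathsf B}\big[\mu(u\mathcal Z)\mu(\rho\mathcal Z)/\mu(\mathcal Z)\big].$$
Expanding (3.5) and using Lemma 3.5,
$$\mathbb E_{\mathsf B}[\mu(u\mathcal Z)\mu(\rho\mathcal Z)]=s\sum_{x\in A}\mu(u\sigma_x)\mu(\rho\sigma_x)+O(\theta^2)\ge c\gamma\theta-C\theta^2 .$$
In the same way, $\|\mu(u\mathcal Z)\|\le C\theta^{1/2}$ and $\|\mu(\mathcal Z)-1\|\le C\theta$. Since $|\mu(\rho\mathcal Z)|\le C\mu(\mathcal Z)$, dropping the denominator costs at most $C\theta^{3/2}$. Taking $\theta$ small proves the claim.

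*Step 2: comparison with one spin.* Let $g=L^{1/8}\sigma_0$ and $r_k=4^kL$. Starting from $a_0=0$ and $v_0=u$, define
$$a_{k+1}=a_k+c\,4^{k/8}\Delta_{3r_k}(v_k),\qquad v_{k+1}=E_{\Lambda_{r_{k+1}}}(u-a_{k+1}g).$$
By induction and Lemma 3.4, each $v_k$ is increasing. That lemma also shows that $E_{\Lambda_{r_k}}(Cg-u)$ is increasing for $k\ge1$. Adding the two functions gives $a_k\le C$.

Thus, for any $n$, some $k<n$ has $4^{k/8}\Delta_{3r_k}(v_k)\le C/n$. The increasing function $E_{\Lambda_{3r_k}}v_k$ has oscillation $\Delta_{3r_k}(v_k)$. Apply the second part of Lemma 3.4 to it at scale $2r_k$. With $a=a_{k+1}\ge a_1\ge c(\gamma)$, $w=u-ag$ and $r=4^{n+1}L$, we conclude that
$$E_{\Lambda_r}w\quad\text{and}\quad E_{\Lambda_r}\big(\tfrac Cn\,g-w\big)\quad\text{are increasing.}$$

*Step 3: averaging.* Let $u_x,w_x$ denote translates. If $|x-y|_\infty\ge2r$, conditional independence and (2.1) give $\operatorname{Cov}(w_x,w_y)\le Cn^{-2}L^{1/4}\Gamma_{xy}$. For the remaining pairs, FKG gives $\operatorname{Cov}(w_x,w_y)\le C+CL^{1/4}\Gamma_{xy}$. Put $N=KL$ and
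$$\tilde M=a^{-1}L^{-1/8}N^{-15/8}\sum_{x\in\Lambda_{N-2L}}u_x .$$
Then $\|\tilde M-M_N\|^2\le C(\gamma)(n^{-2}+16^nK^{-7/4}+K^{-1})$, where the last term accounts for $\Lambda_N\setminus\Lambda_{N-2L}$. Each $\ell$-square meets the supports of at most $4L^2$ translates. Hence Cauchy–Schwarz gives $\mathcal E_\ell(\tilde M)\le C(\gamma)K^{-7/4}\mathcal E_\ell(u)$. Choose $n$ large, and then $K$. ∎

## 4. Dynamical tools

### 4.1. Coarse graining

We partition the lattice into patches and corridors, as in [OP]. Let $\eta$ be a small negative power of $2$, and let $\ell$ be large and dyadic. The squares of the $\ell$-grid are called *cells*. Each cell $i$ contains a concentric square $Q_i$, its *patch*. All patches have the same side, which lies in $[(1-3\eta)\ell,(1-2\eta)\ell]$.

Let $U$ be a rectangle of cells, and let $W$ be the complement of the patches in $U$. Then $W$ is a square network of junctions linked by corridors of width $O(\eta\ell)$ and length at least $\ell/2$. By Theorem 2.2, under $\phi_W$ each corridor is cut by a dual path with probability at least $1-e^{-c/\eta}$, conditionally on the others. Fix $\eta$ so that this exceeds $9/10$. Counting self-avoiding chains of corridors gives
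$$\phi_W(\text{a given cell is joined to distance }d\ell)\le Ce^{-cd}.\tag{4.1}$$

**Definition 4.1.** An *$(m,\kappa)$-channel* at scale $\ell$ consists of:

- a patch $Q$ that is a union of squares $b$ of the $(\ell/m)$-grid;
- a probability space $(\mathcal Y,\lambda)$;
- a kernel $k(y,x)\in[\kappa,1/\kappa]$, defined for $y\in\mathcal Y$ and real vectors $x=(x_b)_{b\subset Q}$, which is $\kappa^{-1}$-Lipschitz in $x$ and satisfies $\int k(y,x)\lambda(dy)=1$.

An *input* is a vector $I=(I_b)$ of functions of $\sigma_Q$. The *standard input* is $(M_b)$. Given $\sigma$, each cell $i$ independently emits $\chi_i\sim k(y,I^i)\lambda(dy)$, where $I^i$ is the translate of $I$ to that cell.

The channel is *$\delta$-screening* for $I$ if, for every $y$, the laws of $\sigma_Q$ under the measures proportional to $k(y,I)\mu^\xi_{\rm cell}$ are within total variation distance $\delta$ of each other as $\xi$ varies.

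**Lemma 4.2.** *For every $\delta>0$ there are a dyadic $m$ and $\kappa,\delta_0>0$ with the following property. At every large dyadic scale $\ell$ there is an $(m,\kappa)$-channel that is $\delta$-screening for every input with $\max_b\|I_b-M_b\|_\mu\le\delta_0$.*

*Proof.* Let $\gamma$ be small. The constants $C$ below do not depend on it. Let $\Lambda'$ be the concentric square of side $(1-\eta)\ell$ in the cell. For a boundary condition $\zeta$ on $\Lambda'$, let $\rho^Q_\zeta\in[1/C,C]$ be the density of $\mu^\zeta_{\Lambda'}$ relative to $\mu$ on $Q$. Sample $\zeta$ and $\sigma$ independently from $\mu$.

As $Q$ grows, $\rho_\zeta^Q(\sigma)$ is a bounded martingale. Divide the permitted range of sides into a dyadic number, at least $\gamma^{-4}$, of equal steps. Some consecutive pair $Q'\subset Q$ then satisfies $\|\rho^Q_\zeta-\rho^{Q'}_\zeta\|\le C\gamma^2$. Take this $Q$ as the patch, and write $\rho_\zeta=\rho^Q_\zeta$.

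Apply Proposition 3.7 to $Q'\subset Q\subset\Lambda'$ with accuracy $\gamma^2$, obtaining $Y=Y_s$ on $A=Q\setminus Q'$. Only finitely many shapes occur, so the constants are uniform in $\ell$. We claim that consecutive terms of
$$\rho_\zeta(\sigma),\qquad\mathbb E[\rho_\zeta\mid\zeta,\sigma_{Q'},Y],\qquad\mathbb E[\rho_\zeta\mid\zeta,Y]=\mu^Y(\rho_\zeta),\qquad\mu^{\Pi Y}(\rho_\zeta)$$
are within $C\gamma^2$ in $L^1$. For the first pair this follows from the choice of $Q'$. The ratio of the second pair is the density of $\mu^{\zeta,Y}_{\Lambda'}$ relative to $\mu^Y$ on $Q'$, so Proposition 3.7 applies. The third pair is covered by Lemma 3.6, if $m$ is large.

After rescaling, $\Pi Y$ is the vector $T=\mathbf M+Z$, where $\mathbf M=(M_b)_{b\subset A}$ and $Z$ has i.i.d. centered Gaussian coordinates. Their variance is bounded above and below independently of $\ell$. Let $g$ be the density of $Z$, and set
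$$e(y)=\mathbb E\big[|\rho_\zeta(\sigma)-\mu^{\Pi Y}(\rho_\zeta)|\ \big|\ T=y\big],\qquad\text{so that}\quad\mathbb E\,e(T)\le C\gamma^2 .$$
For a boundary condition $\xi$ on the cell, the density $\rho_\xi$ on $Q$ is the average of $\rho_\zeta$ under a law at most $C\mu(d\zeta)$, by (3.1). Hence
$$\inf_{a\in\mathbb R}\mathbb E\big[|\rho_\xi-a|\ \big|\ T=y\big]\le Ce(y)\qquad\text{for all }\xi\text{ and }y.\tag{4.2}$$

Let $\mathcal Y=\{y:|y|\le R_0,\ e(y)\le\gamma\}$, where $R_0$ is independent of $\ell$ and so large that $p=\mathbb P(T\in\mathcal Y)\ge1-C\gamma$. Let $\lambda$ be the law of $T$ conditioned on $\mathcal Y$. Ignoring the coordinates of $x$ outside $A$, define
$$k(y,x)=(1-\gamma)\,p\,\frac{g(y-x)}{\mu(g(y-\mathbf M))}+k_0(x),\qquad k_0(x)=1-(1-\gamma)\,\mathbb P(x+Z\in\mathcal Y).$$
The denominator is bounded below on $\mathcal Y$, and $k_0\ge\gamma$. So this is an $(m,\kappa)$-channel for some $\kappa$ independent of $\ell$.

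We have $\mu(k(y,\mathbf M))=1$ and $\mu(k_0(\mathbf M))\le C\gamma$. By (4.2),
$$\inf_a\mu\big(k(y,\mathbf M)\,|\rho_\xi-a|\big)\le C\gamma.$$
Since $k$ is Lipschitz, these relations persist up to $O(\gamma)$ when $\mathbf M$ is replaced by $I$, provided $\delta_0$ is small. As $\rho_\xi\ge1/C$, the law proportional to $k(y,I)\rho_\xi\mu$ is then within $C\gamma$ of the law proportional to $k(y,I)\mu$. Take $C\gamma\le\delta/2$. ∎

For a function $G$ of $\chi=(\chi_i)$, let $D_iG$ be its oscillation in the $i$-th coordinate, and set
$$\mathcal D(G)=\mathbb E\sum_i(D_iG)(\chi)^2 .$$

**Proposition 4.3.** *Let $V$ be a rectangle of cells and $\nu=\mu_V^\xi$, and consider an $(m,\kappa)$-channel with input $I$. The following hold with $C=C(m,\kappa)$.*

(a) *For every bounded $G$, the function $F=\mathbb E[G(\chi)\mid\sigma]$ satisfies*
$$\mathcal E^\nu_\ell(F)\le C\,\mathcal D(G),\qquad\mathcal E^\nu_1(F)\le C\,\mathcal D(G)\max_b\mathcal E_1^\mu(I_b).$$

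(b) *There is an absolute $\delta_\star>0$ such that, if the channel is $\delta_\star$-screening for $I$, then for every $f$ the function $G=\mathbb E[f\mid\chi]$ and the corresponding $F$ satisfy*
$$\|f-F\|^2\le\mathbb E(f-G)^2\le C\,\mathcal E^\nu_\ell(f),\qquad\mathcal D(G)\le C\,\mathcal E^\nu_\ell(f).$$

*Proof.* (a) An $\ell$-square meets at most four cells. Since $k\in[\kappa,1/\kappa]$, changing its spins changes $F$ by at most $C\sum_i\mathbb E[D_iG\mid\sigma]$, summed over those cells. This gives the first bound.

Let $\nabla_x$ denote the effect of flipping the spin at $x$. It vanishes on $F$ unless $x$ lies in a patch. For $x\in Q_i$, the Lipschitz bound on $k$ gives
$$|\nabla_xF|\le C\,|\nabla_xI^i|\;\mathbb E[D_iG\mid\sigma].$$
The last factor depends only on the spins outside cell $i$. Condition on these and apply (3.1) to obtain the second bound.

(b) Given $\chi=y$, the law of $\sigma$ is $\nu_y\propto\nu\prod_ik(y_i,I^i)$. We first prove a Poincaré inequality for $\nu_y$, uniformly in $y$.

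Consider this posterior on a rectangle of cells $U\subset V$, with the spins outside $U$ fixed, and take its marginal on the patches. Let $c_{ij}$ bound the change in total variation of the conditional law of patch $i$, given the other patches, when we alter patch $j$. If $j$ is a cell outside $U$, we alter the boundary spins in $j$ instead. Screening gives $c_{ij}\le\delta_\star$.

By (4.1) and Lemma 3.1, altering a distant cell $j$ multiplies the conditional law of patch $i$ by a factor $1+O(e^{-c|i-j|})$. This remains true after the tilt by $k(y_i,I^i)$. Hence
$$c_{ij}\le\min\{\delta_\star,Ce^{-c|i-j|}\}$$
with absolute constants. Fix $\delta_\star$ so that all row and column sums are at most $1/2$.

Suppose two boundary conditions on $U$ differ in one cell. Dobrushin's comparison theorem couples the patches with at most one disagreement in expectation. Given the patches, the corridors have an Ising law. Change the disagreeing patches and the boundary cell one at a time, and apply Lemma 2.4 and (4.1). This couples the two posteriors so that the expected number of disagreeing cells is at most an absolute constant $C_0$.

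Now run the dynamics for $\nu_y$ that resamples each $K\times K$ square of cells, intersected with $V$, at rate one. A single disagreeing cell is erased by $K^2$ blocks and borders at most $4K$ others. Fix $K$ with $K^2-4KC_0\ge1$. By path coupling the dynamics contracts at rate $1$, so its gap is at least $1$ [LPW, Chapters 13–14]:
$$\operatorname{Var}_{\nu_y}f\le\sum_U\nu_y\big(\operatorname{Var}_{\nu_y}(f\mid\sigma_{V\setminus U})\big).\tag{4.3}$$
Averaging over $y$ gives $\mathbb E(f-G)^2\le\sum_U\nu(\operatorname{Var}_Uf)$. Apply Lemma 3.2 to each $U$ with $(\ell/2)$-squares, each of which lies in at least $\ell^2/4$ $\ell$-squares. This bounds the sum by $C\mathcal E_\ell^\nu(f)$. Jensen's inequality gives $\|f-F\|^2\le\mathbb E(f-G)^2$.

Finally, fix $y$ and arbitrary values $y_i'$, and let $w_i=k(y_i',I^i)/k(y_i,I^i)$. Replacing $y_i$ by $y_i'$ changes $G$ by $\operatorname{Cov}_{\nu_y}(f,w_i)/\nu_y(w_i)$. By (4.3), $\operatorname{Var}_{\nu_y}(\sum a_iw_i)\le C\sum a_i^2$. By duality,
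$$\sum_i\operatorname{Cov}_{\nu_y}(f,w_i)^2\le C\operatorname{Var}_{\nu_y}f.$$
Taking the supremum over the $y_i'$ and averaging over $y$ gives $\mathcal D(G)\le C\,\mathbb E(f-G)^2$. ∎

From now on, $m,\kappa,\delta_0$ are the absolute constants that Lemma 4.2 provides for $\delta_\star$, and we use its channels. We may assume that $\delta_0\le\frac14\inf_r\|M_r\|_\mu$.

**Corollary 4.4.** *Let $V$ be a square of $J\times J$ cells, and let $f$ be increasing and centered under $\nu=\mu_V^\xi$. There is $F$ with $\|F\|_\infty\le C_J\|f\|$ and $\|f-F\|^2\le C\mathcal E_\ell^\nu(f)$. Moreover,*
$$\operatorname{Var}_\nu f\le C\,\mathcal E^\nu_\ell(f)+C_J\|f\|\operatorname{Cov}_\nu(f,M_V).$$
*The constant $C$ does not depend on $J$.*

*Proof.* Use the standard input in Proposition 4.3(b). Since $|G|\le\kappa^{-2J^2}\|f\|$, the function $F$ is bounded by $C_J\|f\|$ and is $C_J\|f\|$-Lipschitz in the $M_b$. After enlarging $C_J$, the function $C_J\|f\|M_V-F$ is therefore increasing. Now combine (2.1) with the identity $\operatorname{Var}f=\mathbb E(f-G)^2+\operatorname{Cov}(f,F)$. ∎

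### 4.2. Removing a boundary condition

**Lemma 4.5.** *Let $V$ be a square, $h$ a field on $V$, and $\nu=\mu_V^{\xi,h}$. Let $g$ be increasing with $|g|\le1$. Suppose that*
$$\operatorname{Var}_\nu f\le1,\qquad\operatorname{Cov}_\nu(f,g)\ge\gamma,\qquad\mu_V^{+,h}(g)-\mu_V^{-,h}(g)\le\gamma^2/32 .$$
*Then for each $\ell$ there is an increasing function $u$ of $\sigma_V$ with*
$$|u|\le1,\qquad\operatorname{Cov}_{\mu^h}(u,g)\ge\gamma^2/8,\qquad\mathcal E_\ell^{\mu^h}(u)\le4\gamma^{-2}\mathcal E^\nu_\ell(f).$$

*Proof.* Let $\pi$ be the marginal of $\mu^h$ on $V$. Consider the $\ell$-block dynamics for the four measures $\mu_V^{-,h}$, $\nu$, $\pi$, $\mu_V^{+,h}$. Under each measure, the probability that a spin is plus, given any set of other spins, is increasing in those spins. For $\nu$ and $\pi$ it lies between the values for $\mu_V^{-,h}$ and $\mu_V^{+,h}$.

Use common clocks, and resample each block site by site with common uniform variables. This coupling preserves the order $X^-\le X^\nu,X^\pi\le X^+$. Start it from a stationary law on ordered quadruples. Then $\mathbb E|g(X^\nu_t)-g(X^\pi_t)|\le\gamma^2/32$ at every time $t$. Consequently the stationary autocovariances of $g$ under $\nu$ and $\pi$ differ by at most $\gamma^2/8$.

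Let $T=\gamma^2/(4\mathcal E_\ell^\nu(f))$. By (2.4), $\operatorname{Cov}_\nu(f,P^\nu_Tg)\ge\gamma/2$, so $\operatorname{Var}_\nu(P_T^\nu g)\ge\gamma^2/4$. This variance is the autocovariance at time $2T$. Hence the increasing function $u=P^\pi_Tg$ satisfies $\operatorname{Cov}_\pi(u,g)\ge\operatorname{Var}_\pi u\ge\gamma^2/8$. Finally, $\mathcal E^{\mu^h}_\ell(u)\le\mathcal E_\ell^\pi(u)\le1/T$ by (2.4). ∎

## 5. Proof of main results

### 5.1. The exponent and the upper bounds

For dyadic $\ell\le L$, let $\Theta(\ell,L)$ be the least constant such that
$$\mathcal E_L(f)\le\Theta(\ell,L)\,\mathcal E_\ell(f)$$
for every increasing $f$ on every torus of side at least $32L$. By (3.2), $\Theta(\ell,L)\le(L/\ell)^C$. With $R$ and $\ell$ dyadic, define
$$z=\inf_{R\ge2}\ \limsup_{\ell\to\infty}\frac{\log\Theta(\ell,R\ell)}{\log R}.\tag{5.1}$$
Clearly $\Theta(\ell,L)\le\Theta(\ell,\ell')\Theta(\ell',L)$ for $\ell\le\ell'\le L$. Iterating with a nearly optimal $R$ gives $\Theta(1,L)\le L^{z+o(1)}$.

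Let $\pi$ be the Gibbs measure on the torus of side $n$. Apply Lemma 3.2 with dyadic $L\in(n/64,n/32]$, and average over translates. For increasing $f$ this gives
$$\operatorname{Var}_\pi f\le C\,\mathcal E_L(f)\le n^{z+o(1)}\mathcal E_1(f).\tag{5.2}$$
Taking $f=M_L$ shows that $z\ge7/4$.

**Lemma 5.1.** *There is a dyadic $J$ such that, if $L\le n/32$ is a power of $J$ and $f$ is increasing, then*
$$\operatorname{Ent}_\pi f^2\le L^{z+o(1)}\mathcal E_1(f)+C(n/L)^2\pi(f^2),$$
*where $o(1)\to0$ as $L\to\infty$, uniformly in $n$. Moreover, $\operatorname{Ent}_\pi f^2\le n^{z+o(1)}\mathcal E_1(f)$.*

*Proof.* Write $\operatorname{Ent}^*f=\sup_a\operatorname{Ent}(f+a)^2$. Rothaus's inequality [Ro] states that
$$\operatorname{Ent}^*f\le\operatorname{Ent}(f-\mathbb Ef)^2+2\operatorname{Var}f.$$
Let $\mathcal H_\ell(f)=\ell^{-2}\sum_b\pi(\operatorname{Ent}_b^*f)$, summed over all $\ell$-squares. Apply Rothaus's inequality and Lemma 3.2 in a $J\ell$-square, and sum over its translates:
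$$\mathcal H_{J\ell}\le C_0\mathcal H_\ell+CJ^2\mathcal E_{J\ell},$$
with $C_0$ independent of $J$. Also $\mathcal H_1\le C\mathcal E_1$. Take $J\ge C_0$. Since $z>1$, iteration gives $\mathcal H_L(f)\le L^{z+o(1)}\mathcal E_1(f)$ for increasing $f$.

Lemma 3.2 on the torus, averaged over translates, now gives the first claim. For the second, apply the first to $f-\pi(f)$ with $L\asymp n$, and use Rothaus's inequality and (5.2). ∎

### 5.2. A slow magnetization along a sequence of scales

**Definition 5.2.** We call $M_r$ *$(\delta,t)$-slow at level $\ell$* if some function $\tilde M$ of $\sigma_{\Lambda_r}$ satisfies
$$\|\tilde M-M_r\|_\mu\le\delta,\qquad\mathcal E_\ell^\mu(\tilde M)\le1/t .$$

**Proposition 5.3.** *For all $\delta,\epsilon>0$ there are arbitrarily large dyadic $R$ such that $M_{R\ell}$ is $(\delta,R^{z-\epsilon})$-slow at level $\ell$ for infinitely many dyadic $\ell$.*

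*Proof.* Assume $\epsilon<1/2$. No constant in this proof depends on $R$ or $\ell$.

*Step 1: choosing the scale.* Fix a large dyadic $R_1$. By (5.1), for infinitely many $\ell$ there is an increasing $f$, on a torus of side at least $32R_1\ell$, with
$$\mathcal E_{R_1\ell}(f)\ge\tfrac12R_1^z\,\mathcal E_\ell(f)>0.$$
Let $R$ maximize $R^{-z+\epsilon}\mathcal E_{R\ell}(f)$ over dyadic $R\in[1,R_1]$. The maximum lies between $\frac12R_1^\epsilon\mathcal E_\ell(f)$ and $R^C\mathcal E_\ell(f)$, so $R\to\infty$ with $R_1$. Pass to a subsequence of $\ell$ along which $R$ is constant, and put $L=R\ell$. For any dyadic $J\le R$, maximality and (3.2) give
$$\mathcal E_{8L}(f)+J\,\mathcal E_{L/J}(f)+R^{z-\epsilon}\mathcal E_\ell(f)\le C\,\mathcal E_L(f).$$

Let $V=\Lambda_{8L}$. Average over the translates of $V$ and over the spins outside them. This yields a boundary condition $\xi$ and, after normalization, an increasing $f$ that is centered under $\nu=\mu_V^\xi$ and satisfies
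$$\nu(\operatorname{Var}_{\Lambda_L}f)=1,\qquad\|f\|\le C,\qquad\mathcal E^\nu_{L/J}(f)\le C/J,\qquad\mathcal E_\ell^\nu(f)\le CR^{-z+\epsilon}.$$

*Step 2: correlation with the magnetization.* Apply Corollary 4.4 on $V$ with cells of side $L/J$, and truncate $f$ at $\pm\|F\|_\infty$. Truncation preserves monotonicity, does not increase the Dirichlet forms, and moves $f$ by at most $\|f-F\|\le CJ^{-1/2}$. Apply the corollary again on $\Lambda_L$, conditionally on its exterior, and integrate. For large $J$ the truncated function satisfies
$$\tfrac12\le C/J+C_J\,\nu(\operatorname{Cov}_{\Lambda_L}(f,M_L)).$$
Fix $J$ large. By (2.3), we may also truncate $M_L$ at a large constant. After rescaling, we have increasing functions $f,g$ bounded by $1$, with $g$ a $1$-Lipschitz function of $M_L$, and an absolute $\gamma>0$ such that
$$\nu(w)\ge4\gamma\quad\text{for }w=\operatorname{Cov}_{\Lambda_L}(f,g)\in[0,1],\qquad\mathcal E^\nu_\ell(f)\le CR^{-z+\epsilon}.$$

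*Step 3: a screening field.* Let $A=\Lambda_{4L}\setminus\Lambda_{2L}$. We claim that for large $\ell$ some field $h$ on $A$ satisfies
$$\|h\|_\infty\le CL^{-15/8},\qquad\nu^h(w)\ge\gamma,\qquad\mu_V^{+,h}(g)-\mu_V^{-,h}(g)\le\gamma^2/32.\tag{5.3}$$
If $\sigma\sim\nu$, then $\mathbb E\,\nu^{Y_s}(w)=\nu(w)$, so $\nu^{Y_s}(w)\ge2\gamma$ with probability at least $2\gamma$. By (3.1), this event has probability at least $c\gamma$ when $\sigma\sim\mu$, for every $s$. By Proposition 3.7, we can choose $s\le CL^{-7/4}$ so that
$$\mu_V^{+,Y_s}(g)-\mu_V^{-,Y_s}(g)\le\gamma^2/64$$
except with probability $c\gamma/4$.

Each of the three expectations in (5.3) has the form $\mu^h(\rho v)/\mu^h(\rho)$. Here $\rho\in[1/C,C]$ is a density on $A$, and $v$ is a function of $\sigma_A$ bounded by $1$, with neither depending on $h$. By Lemma 3.6, for a fine enough grid of mesh proportional to $L$, replacing $Y_s$ by $h=\Pi Y_s$ changes each by at most $\gamma^2/128$, except with probability $c\gamma/4$.

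Finally, $\Pi Y_s$ takes a bounded number of values, each with $L^2$ norm $O(L^{-15/8})$. So the first bound in (5.3) fails with probability at most $c\gamma/4$ if $C$ is large. This proves the claim.

Since $h$ vanishes on $\Lambda_L$, FKG gives $\operatorname{Cov}_{\nu^h}(f,g)\ge\nu^h(w)\ge\gamma$.

*Step 4: removing the boundary condition and the field.* Let $(\pi_1,\pi_2)$ be either $(\nu^h,\nu)$ or $(\mu,\mu^h)$. By (2.3), every moment of $d\pi_1/d\pi_2$ is bounded. So for large $R$ this density exceeds $R^\epsilon$ with $\pi_1$-probability at most $R^{-z-2}$. Bound each conditional variance under $\pi_1$ using the conditional mean under $\pi_2$. For a function $v$ of $\sigma_V$ with $|v|\le1$, this gives
$$\mathcal E_\ell^{\pi_1}(v)\le R^\epsilon\mathcal E^{\pi_2}_\ell(v)+CR^{-z}.$$
Apply this inequality before and after Lemma 4.5. We obtain an increasing function $u$ of $\sigma_V$ with
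$$|u|\le1,\qquad\operatorname{Cov}_{\mu^h}(u,g)\ge\gamma^2/8,\qquad\mathcal E^\mu_\ell(u)\le CR^{-z+3\epsilon}.$$

The covariance equals $\operatorname{Cov}_\mu(u,v)$ for $v=e^{\langle h,\sigma\rangle}(g-\mu^h(g))/\mu(e^{\langle h,\sigma\rangle})$. By (2.3), capping $\langle h,\sigma\rangle$ in the numerator at a large constant changes it by at most $\gamma^2/16$. One spin flip changes the capped function by at most $CL^{-15/8}$. Hence (2.1) gives $\operatorname{Cov}_\mu(u,M_{8L})\ge c$.

By Proposition 3.8, $M_{8KR\ell}$ is $(\delta,cR^{z-3\epsilon})$-slow at level $\ell$, where $K=K(\delta)$. Renaming $R$ and $\epsilon$ completes the proof. ∎

### 5.3. From a sequence of scales to all scales

**Proposition 5.4.** *There are absolute constants $c>0$ and dyadic $K_0$ with the following property. For every $\epsilon>0$ there are arbitrarily large dyadic $R$ such that, for all sufficiently large dyadic $r$ and all $t>0$: if $M_r$ is $(\delta_0,t)$-slow at level $1$, then $M_{K_0Rr}$ is $(\delta_0,cR^{z-\epsilon}t)$-slow at level $1$.*

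*Proof.* Assume $\epsilon<1/2$. We first fix some constants. For dyadic $L$ and $K\ge4$, let $\nu=\mu^+_{\Lambda_{KL}}$, and let $g$ be the truncation of $M_L$ at $\pm1$. By (3.1), (2.3) and $\mu(M_L^2)\asymp1$, there are $c_3,C_3>0$, independent of $K$ and $L$, with
$$\operatorname{Cov}_\nu(M_L,g)\ge2c_3,\qquad\|M_L\|_\nu\le C_3.$$
Let $\gamma=c_3/(C_3+c_3)$. Fix $K$ so that $\Delta_{KL}(g)\le\Delta_{KL}(M_L)\le CK^{-1/8}\le\gamma^2/32$.

*Step 1: transport.* We claim that there are arbitrarily large $R$ such that, for *every* large dyadic $\ell$ and $L=R\ell$, some $f$ satisfies
$$\|f-M_L\|_\nu\le c_3/2,\qquad\mathcal E^\nu_\ell(f)\le CR^{-z+\epsilon}.\tag{5.4}$$

Take $R$ large from Proposition 5.3, with a small absolute $\delta$. Let $\ell'$ be one of the scales it provides, and let $\tilde M$ be the slow function. By (3.1), the bounds on $\tilde M$ also hold under $\mu^+_{\Lambda_{KR\ell'}}$, up to absolute factors. Apply Proposition 4.3(b) to $\tilde M$ with the standard input at scale $\ell'$. We obtain $G$ and $F$ with
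$$\|F-M_{R\ell'}\|\le c_3/4,\qquad\mathcal D(G)\le CR^{-z+\epsilon},\qquad\|G\|_\infty\le C_R .$$

Both $\|F-M_{R\ell'}\|^2$ and $\mathcal D(G)$ are expectations of functions of the $(KRm)^2$ magnetizations of the $(\ell'/m)$-grid. These functions grow at most quadratically and are locally Lipschitz, with bounds independent of $\ell'$. By Theorem 2.1(c) and (2.3), expectations of such functions converge uniformly over this class as the scale tends to infinity.

Fix $\ell'$ large. For any dyadic $\ell\ge\ell'$, rescale the patches and feed the *same* kernel $k$ and the *same* function $G$ with the magnetizations of the $(\ell/m)$-grid. The two expectations change by as little as we wish. The resulting function $f=\mathbb E[G\mid\sigma]$ satisfies (5.4) by Proposition 4.3(a), which does not require screening.

*Step 2: substitution.* Suppose that $M_r$ is $(\delta_0,t)$-slow at level $1$, and put $\ell=mr$. Use the translates of its slow approximation as the input $I$. By Lemma 4.2, the channel at scale $\ell$ is $\delta_\star$-screening for $I$. Apply both parts of Proposition 4.3 to the function $f$ of (5.4). For large $R$ this gives $F'$ with
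$$\|F'-M_L\|_\nu\le c_3,\qquad\mathcal E_1^\nu(F')\le C\,\mathcal E^\nu_\ell(f)/t\le CR^{-z+\epsilon}/t .$$

Apply Lemma 4.5, with $h=0$ and blocks of side $1$, to $F'/(C_3+c_3)$. It yields an increasing function $u$ of $\sigma_{\Lambda_{KL}}$ with
$$|u|\le1,\qquad\operatorname{Cov}_\mu(u,g)\ge\gamma^2/8,\qquad\mathcal E_1^\mu(u)\le CR^{-z+\epsilon}/t.$$
Since $K^{15/8}M_{KL}-g$ is increasing, $\operatorname{Cov}_\mu(u,M_{KL})\ge c$. Proposition 3.8 with accuracy $\delta_0$ completes the proof. ∎

Every $M_r$ is $(0,t)$-slow at level $1$ for some $t>0$, so we can start from a large $r$ and iterate Proposition 5.4. Moreover, $\log(cR^{z-\epsilon})/\log(K_0R)\to z-\epsilon$ as $R\to\infty$. This gives the following.

**Corollary 5.5.** *For every $\epsilon>0$ there is $C_\epsilon$ such that, for all large $N$, some $M_r$ with $r\in[N/C_\epsilon,N]$ is $(\delta_0,r^{z-\epsilon})$-slow at level $1$.*

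### 5.4. Mixing on the torus and relaxation in the plane

Start the Glauber dynamics on the torus from all-plus. Let $\varphi_t$ be the density of its law relative to $\pi$, and let $H(t)=\operatorname{Ent}_\pi\varphi_t$. By reversibility and monotonicity, $\varphi_t=P_t\varphi_0$ is increasing. We also have the standard bounds
$$H(0)\le Cn^2,\qquad H'(t)\le-2\,\mathcal E_1(\sqrt{\varphi_t}).\tag{5.5}$$

***Proof of Theorem 1.*** By (5.5), the second part of Lemma 5.1 and Pinsker's inequality, the chain started from all-plus is within $n^{-3}$ of $\pi$ at some time $t=n^{z+o(1)}$. Under the monotone coupling, the chains from all initial states agree at time $t$, except with probability at most $n^2\mathbb E_+[X_t(0)]\le2/n$. Hence $t_{\rm mix}\le n^{z+o(1)}$.

Conversely, let $\tilde M$ be the slow function of Corollary 5.5 with $N=n/4$. By (3.1) and the choice of $\delta_0$,
$$\operatorname{Var}_\pi\tilde M\ge c,\qquad\mathcal E_1^\pi(\tilde M)\le C_\epsilon'\,n^{-z+\epsilon}.$$
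Thus $\mathrm{gap}^{-1}\ge n^{z-o(1)}$, and the theorem follows from $t_{\rm mix}\ge c\,\mathrm{gap}^{-1}$. The same test function works in a box with any boundary condition, which proves Remark 1.1. ∎

***Proof of Theorem 2.*** Let $\mathsf m(t)=\mathbb E_+[X_t(0)]$. By monotonicity and spin-flip symmetry, $\|P_t\sigma_0\|_\mu\le\mathsf m(t)$. The autocorrelation at time $2t$ equals $\|P_t\sigma_0\|^2_\mu$. It therefore suffices to bound $\|P_t\sigma_0\|_\mu$ from below and $\mathsf m(t)$ from above.

For the lower bound, use Corollary 5.5 to pick $r\asymp_\epsilon t^{1/(z-\epsilon)}$ whose slow function satisfies $t\,\mathcal E_1(\tilde M)\le\delta_0^2$. By (2.4), $\|P_tM_r\|\ge\|M_r\|-3\delta_0\ge c$. By translation invariance, $\|P_tM_r\|\le r^{1/8}\|P_t\sigma_0\|$. Since $\epsilon$ is arbitrary, $\|P_t\sigma_0\|\ge t^{-1/(8z)-o(1)}$.

For the upper bound, let $L$ be the largest power of $J$ with $L^{z+\epsilon}\le t$. Consider a torus whose side $n$ is a multiple of $32L$. For large $t$, (5.5) and the first part of Lemma 5.1 give
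$$H(t)\le Cn^2\exp(-L^{\epsilon/2})+C(n/L)^2\le C(n/L)^2 .$$
Let $b$ range over the $L$-grid. Hölder's inequality over four classes of non-adjacent squares, together with (2.3), gives $\log\pi(\exp\sum_bM_b)\le C(n/L)^2$. By the entropy inequality,
$$(n/L)^2L^{1/8}\,\mathbb E_+[X_t(0)]=\mathbb E_+\sum_bM_b(X_t)\le H(t)+\log\pi\Big(\exp\sum_bM_b\Big)\le C(n/L)^2 .$$
Letting $n\to\infty$ gives $\mathsf m(t)\le CL^{-1/8}$. Since $\epsilon$ is arbitrary, $\mathsf m(t)\le t^{-1/(8z)+o(1)}$. ∎
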